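\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BC}{\mathbb C}
\newcommand{\unit}{\mathbf 1}
\newcommand{\g}{\mathfrak g}
\newcommand{\dd}{\mathfrak d}
\newcommand{\s}{\mathfrak s}
\newcommand{\p}{\mathfrak p}
\newcommand{\m}{\mathfrak m}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ho}{\operatorname{H}}
\newcommand{\G}{\mathcal G}
\newcommand{\W}{\mathcal W}
\newcommand{\PP}{\mathcal P}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
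\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\begin{document}

\title[Flows on graphs and orientation of knots]{Flows on graphs and the orientation problem for knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the commutative graph complex with coefficients in integer flows is quasi-isomorphic to a sum of graph complexes of links. As a consequence, a metric Lie algebra in a $\BQ$-linear symmetric monoidal category cannot detect the orientation of knots if it has a regular grading element. We deduce that no finite-dimensional metric Lie superalgebra, simple or not, can do so.
\end{abstract}

\maketitle

\section{Introduction}

Let $\overline{\Emb}(\BR,\BR^d)$ be the space of long knots in $\BR^d$ modulo immersions. For $d\ge4$, Arone, Lambrechts, Turchin and Voli\'c \cite{ALTV} proved that its rational homotopy groups are given by the $E^2$ page of a Bousfield--Kan spectral sequence. This page is the homology of a complex of hairy graphs, and it splits according to the number $g$ of loops and the number $k$ of hairs \cite{Tur,AT}. For odd $d$, the part of lowest degree in each summand is dual to the space $\PP_{g,k}$ of connected Jacobi diagrams with $g$ loops and $k$ unlabelled legs. The same spaces classify the primitive rational Vassiliev invariants of classical framed knots \cite{BN}.

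Reversing the orientation of a knot acts on $\PP_{g,k}$ by $(-1)^k$, and a basic open question about the $E^2$ page is whether this action is trivial. The \emph{odd Vassiliev conjecture} says that $\PP_{g,k}=0$ for odd $k$. It would imply that rational Vassiliev invariants do not separate knots, even prime unoriented ones \cite{Ku1}. The conjecture is elementary for $g\le2$. It was proved for $g=3$ by Moskovich and Ohtsuki \cite{MO}, for $g=4$ by Kuperberg \cite{Ku2}, and for $g+k\le13$ by Kneissler \cite{Kn}.

The natural way to look for a counterexample is to evaluate diagrams on a \emph{metric Lie algebra}, that is, a Lie algebra with a nondegenerate invariant symmetric form. Every weight system arises from such an object in some symmetric monoidal category \cite{HV}. Semisimple Lie algebras and basic classical Lie superalgebras give nothing, because they have a Chevalley automorphism. A general metric Lie algebra has no such symmetry.

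Our main result on this problem is the following.

\begin{thm}\label{T:main}
Let $\g$ be one of the following.
\begin{enumerate}
\item A metric Lie algebra in an additive $\BQ$-linear symmetric monoidal category, which has an element $h\colon\unit\to\g$ and a finite decomposition $\g=\bigoplus_{n\in\BZ}\g_n$ such that $\ad h=n$ on $\g_n$ and $\g_0$ is abelian.
\item A finite-dimensional complex Lie superalgebra with an even nondegenerate invariant supersymmetric form.
\end{enumerate}
Then every Jacobi diagram with an odd number of legs evaluates to zero on $\g$. Hence the Vassiliev invariants defined by $\g$ and its representations agree on every knot and its inverse.
\end{thm}

In (1) the category need not be abelian or have a fibre functor, and the proof uses neither an automorphism of $\g$ nor any classification. Part (2) follows from (1) and Kac's classification. The theorem falls short of the odd Vassiliev conjecture, which we do not prove.

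The proof appears at the end of the paper. It rests on a computation of graph cohomology in all degrees. A grading on $\g$ refines the value of a graph $\Gamma$ into a sum over the integer flows on $\Gamma$. We therefore study the graph complex in which each graph carries a flow. Call the flow a \emph{Wilson flow} if its support is a disjoint union of simple cycles and paths. Graphs with Wilson flows span a subcomplex. It is a sum of the graph complexes for knots and links \cite{CCL}, with the support of the flow playing the role of the link.

\begin{thm}\label{T:flow}
The inclusion of the graphs with Wilson flows into the complex of all graphs with integer flows is a quasi-isomorphism. This holds for every number of loops and legs, in both parities, and with coefficients in any local system.
\end{thm}

The philosophy comes from Borcherds \cite{Bo}, who showed that a graded Lie algebra with a suitable form is built from its degree zero part and a space of generators. Theorem \ref{T:flow} is a universal version of this principle in all loop orders. Its proof cancels the edges along which a flow first merges and then divides. Edges of this type play a similar role in the Koszul theory of Lie bialgebras \cite{MV}. Our graphs have directed cycles, and the cancellation terminates for the same reason as the Euclidean algorithm.

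One would like to pass from flows to hairs. A hairy graph is a graph $\Gamma$ with a polynomial function on $\Ho_1(\Gamma)$, while Theorem \ref{T:flow} treats finitely supported functions on $\Ho_1(\Gamma;\BZ)$. The two cases may well differ, since the analogue of the odd Vassiliev conjecture for flows is false (Corollary \ref{C:false}).

Section \ref{S:graphs} sets up the complexes. Section \ref{S:necks} proves Theorem \ref{T:flow} and draws its consequences for Jacobi diagrams. Section \ref{S:proof} proves Theorem \ref{T:main}.

\section{Graph complexes with local coefficients}\label{S:graphs}

In this section we fix our conventions, which are standard apart from the flows. See \cite{CV} for orientations and \cite{Ku2} for twisted Jacobi diagrams.

Fix $g,n\ge0$ with $2g-2+n>0$. We need the following notions.
\begin{itemize}
\item A \emph{graph} is finite and connected, has first Betti number $g$, and has $n$ numbered univalent vertices called \emph{legs}. The word \emph{vertex} is reserved for the other vertices, which have valence at least three. Loops and multiple edges are allowed.
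\item $E_\Gamma$ is the set of \emph{internal} edges of $\Gamma$, those not ending at a leg. We write $\det E_\Gamma$ for the top exterior power of $\BQ^{E_\Gamma}$.
\item A \emph{splitting} of a vertex $v$ divides the half-edges at $v$ into two sets of size at least two. These are attached to two new vertices $v',v''$, which are joined by a new edge $e$.
\item A \emph{local system} $V$ is a functor to $\BQ$-vector spaces from the groupoid of graphs and homotopy classes of homotopy equivalences fixing the legs.
\end{itemize}
The graph complex with coefficients in $V$ is
\[
\G(V)=\bigoplus_\Gamma\big(\det E_\Gamma\otimes V(\Gamma)\big)_{\Aut\Gamma},
\]
graded by the number of internal edges. The differential $\delta$ is the sum over all splittings. It puts the new edge first and transports $V$ along the collapse of that edge.

The even and odd hairy graph complexes, with numbered hairs, correspond to $V=\BQ$ and $V=\det\Ho_1$. The top degree of $\G(V)$ consists of the trivalent graphs, and we write $\PP(V)$ for the cohomology in that degree. By \cite{CV}, the space $\PP(\det\Ho_1)$ is spanned by Jacobi diagrams modulo the AS and IHX relations.

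Choose $s$ with $0\le 2s\le n$, and declare $s$ of the legs to be \emph{sources} and $s$ others to be \emph{sinks}.

\begin{defin}
A \emph{flow} on $\Gamma$ is an integral $1$-chain $p$ whose boundary is the sum of the sinks minus the sum of the sources. An edge is \emph{active} if $p$ is nonzero on it. The flow is a \emph{Wilson flow} if at most two active half-edges meet at each vertex.
\end{defin}

Collapsing an internal edge that is not a loop induces a bijection on flows. So the sets $\Fl(\Gamma)$ of flows give a local system $\BQ[\Fl]$. For $s=0$ it is $\BQ[\Ho_1(\Gamma;\BZ)]$. The complex $\G(\BQ[\Fl]\otimes V)$ is a direct sum of terms indexed by the isomorphism classes of pairs $(\Gamma,p)$.

A splitting of a graph with a Wilson flow again has a Wilson flow, so these pairs span a subcomplex
\[
\W(V)\subset\G(\BQ[\Fl]\otimes V).
\]
Theorem \ref{T:flow} asserts that this inclusion is a quasi-isomorphism for all $g$, $n$, $s$ and $V$.

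The support of a Wilson flow consists of $s$ paths from sources to sinks, carrying flow $1$, and of oriented cycles, each carrying a positive integer. Splittings preserve the endpoints of the paths and the integers on the cycles, so $\W(V)$ is a direct sum over these data. Each summand is a complex of graphs attached to a fixed union of lines and circles. For $n=2$, $s=1$ and no circles, it is the complex of graphs on a line that is used to study long knots.

\section{Graph cohomology with coefficients in flows}\label{S:necks}

Direct each active edge along the flow, so that it carries a positive weight. For a vertex $v$, let $i(v)$ and $o(v)$ be the numbers of incoming and outgoing active half-edges. Let $T(v)$ be the total incoming weight, which equals the total outgoing weight.

\begin{defin}
A \emph{neck} of $(\Gamma,p)$ is a sequence of vertices $v_0,\dots,v_r$, with $r\ge0$, such that
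\begin{itemize}
\item $i(v_0)\ge2$ and $o(v_r)\ge2$;
\item for each $j<r$ we have $o(v_j)=i(v_{j+1})=1$, and the outgoing edge of $v_j$ is the incoming edge of $v_{j+1}$.
\end{itemize}
These $r$ edges are the \emph{edges of the neck}.
\end{defin}

The vertices of a neck are distinct. Indeed, if $v_a=v_b$ with $a<b$, then following incoming edges backwards gives $v_0=v_{b-a}$, although $i(v_0)\ge2$ and $i(v_{b-a})=1$. A neck is recovered from any of its vertices by walking backwards while $i=1$ and forwards while $o=1$. So distinct necks are disjoint. The function $T$ is constant on a neck $N$, and we denote its value by $T(N)$.

\begin{lemma}\label{L:exists}
A flow is a Wilson flow if and only if it has no neck.
\end{lemma}

\begin{proof}
A Wilson flow clearly has no neck. Conversely, call a vertex \emph{branched} if $i\ge2$ or $o\ge2$, and suppose that there is one. Choose a branched vertex $v$ with $T(v)$ maximal. Reversing the flow if necessary, we may assume that $i(v)\ge2$. If $o(v)\ge2$, then $v$ is a neck by itself.

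Otherwise, follow the outgoing edge of $v$ through unbranched vertices. This path has weight $T(v)\ge2$, so it cannot end at a leg. It cannot repeat an unbranched vertex, since such a vertex has only one incoming edge. Hence it reaches a branched vertex $u$. We have $T(u)\ge T(v)$, and equality holds by maximality. So the path arrives along the only incoming edge of $u$. Then $o(u)\ge2$, and the path is a neck.
\end{proof}

Define
\[
\Phi(\Gamma,p)=\sum_{\text{necks }N}3^{T(N)},
\]
and let $\nu(\Gamma,p)$ be the number of internal edges that are not edges of necks.

\begin{lemma}\label{L:split}
For every splitting of a vertex $v$ of $(\Gamma,p)$, exactly one of the following holds.
\begin{enumerate}
\item[(a)] $\Phi$ decreases.
\item[(b)] $\Phi$ is unchanged, and $\nu$ increases by one.
\item[(c)] $\Phi$ and $\nu$ are unchanged. In this case $v$ lies in a neck, and the splitting inserts the new edge into that neck.
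\end{enumerate}
\end{lemma}

\begin{proof}
Being a neck is a condition on the vertices of the neck alone. So the necks avoiding $v$ before the splitting are exactly the necks avoiding $v'$ and $v''$ afterwards. Call the active half-edges at $v$ \emph{old}.

Suppose first that each of $v',v''$ receives an old incoming and an old outgoing half-edge. Then $i(v),o(v)\ge2$, so $v$ is a neck by itself. Now $T(v')$ is the larger of the old incoming weight and the old outgoing weight at $v'$, and both are less than $T(v)$. Likewise $T(v'')<T(v)$. At most two necks meet $\{v',v''\}$, and $2\cdot3^{T(v)-1}<3^{T(v)}$. So (a) holds.

In all other cases we may assume, after renaming and reversing the flow, that $v'$ receives no old outgoing half-edge. There are three possibilities.

If $v'$ receives no old incoming half-edge either, then $e$ is inactive, and $v''$ has the same active half-edges as $v$. So (b) holds.

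Suppose that $v'$ receives some of the old incoming half-edges but not all. Then $e$ is the only outgoing edge of $v'$, and $i(v'')\ge2$. Hence $v'$ lies in no neck. We also have $i(v)\ge2$, $o(v'')=o(v)$ and $T(v'')=T(v)$. So $v''$ begins a neck exactly when $v$ did, with the same value of $T$, and (b) holds.

Finally, suppose that $v$ has old incoming half-edges and $v'$ receives all of them. Then $e$ has weight $T(v)$. It is the only outgoing edge of $v'$ and the only incoming edge of $v''$, so a neck containing one of $v',v''$ contains $e$. Such necks correspond to necks through $v$. Thus (c) holds if $v$ lies in a neck, and (b) holds if it does not.
\end{proof}

The splittings of type (c) are described by the following complex. For a finite set $Z$, let $K(Z)$ have in degree $r\ge0$ a basis of the sequences $(Z_0,\dots,Z_r)$ of disjoint subsets with union $Z$, where $Z_j\neq\emptyset$ for $0<j<r$. The differential is the sum, with sign $(-1)^j$, over all ways to replace some $Z_j$ by two consecutive sets so that the result is again such a sequence.

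\begin{lemma}\label{L:acyclic}
The complex $K(Z)$ is acyclic.
\end{lemma}

\begin{proof}
If $Z=\emptyset$, the complex is the isomorphism $(\emptyset)\mapsto(\emptyset,\emptyset)$. Otherwise, filter by the number of nonempty sets in the sequence. In the associated graded complex, the differential can only add an empty set at the beginning or at the end. So this complex is a sum, over the ordered partitions of $Z$, of shifted tensor products of two copies of $\BQ\xrightarrow{\cong}\BQ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:flow}]
Let $F_a$ be the span of the terms with $\Phi\le a$. By Lemma \ref{L:split} the $F_a$ are subcomplexes. Their union is the whole complex, and $F_0=\W(V)$ by Lemma \ref{L:exists}. It is therefore enough to show that $F_a/F_{a-1}$ is acyclic for $a\ge1$.

Filter this quotient by $\nu$. The filtration is finite, because $\nu\le3g-3+n$. In the associated graded complex only the splittings of type (c) remain. They do not change the pair $(\bar\Gamma,\bar p)$ obtained by collapsing each neck to a vertex. So the associated graded complex is a direct sum over such pairs.

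Fix $(\bar\Gamma,\bar p)$. Its necks are single vertices $u_1,\dots,u_t$, and $t\ge1$ because $a\ge1$. Let $Z(u_l)$ be the set of inactive half-edges at $u_l$. To recover a graph that collapses to $\bar\Gamma$, we replace each $u_l$ by a neck $v_0,\dots,v_r$. All incoming half-edges must go to $v_0$, and all outgoing ones to $v_r$. The only further choice is the distribution of $Z(u_l)$ among the $v_j$. The valence condition says precisely that each $v_j$ with $0<j<r$ receives a nonempty set.

Order the edges of each neck along the flow. The summand for $(\bar\Gamma,\bar p)$ is then
\[
\Big(K(Z(u_1))\otimes\dots\otimes K(Z(u_t))\otimes\det E_{\bar\Gamma}\otimes V(\bar\Gamma)\Big)_{\Aut(\bar\Gamma,\bar p)}.
\]
The tensor product is acyclic by Lemma \ref{L:acyclic}, and taking coinvariants of a finite group is exact over $\BQ$.
\end{proof}

We now record what the theorem says in the top degree, for $n=0$ and $g\ge2$. Let $\mathcal A^c_j(m)$ be the space of Jacobi diagrams with $2j$ trivalent vertices on $m$ numbered oriented circles, modulo the AS, IHX and STU relations. We require the diagrams to be connected when the circles are included.

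\begin{cor}\label{C:links}
There is an isomorphism
\[
\PP(\BQ[\Fl]\otimes\det\Ho_1)\cong\PP(\det\Ho_1)\oplus\bigoplus_{m\ge1}\ \bigoplus_{0<n_1\le\dots\le n_m}\mathcal A^c_{g-1}(m)_{\Sigma(n_1,\dots,n_m)},
\]
where $\Sigma(n_1,\dots,n_m)$ is the group of permutations preserving the labels $n_l$. The involution $p\mapsto-p$ corresponds to reversing all the circles.
\end{cor}

\begin{proof}
The right side is the top cohomology of $\W(\det\Ho_1)$. A four-valent vertex gives the STU relation if it lies on the support of the flow, and the IHX relation otherwise.
\end{proof}

\begin{cor}\label{C:false}
For some $g$, the involution $p\mapsto-p$ acts nontrivially on $\PP(\BQ[\Fl]\otimes\det\Ho_1)$.
\end{cor}

\begin{proof}
Lin \cite{Lin} constructed a rational finite type invariant that distinguishes a link from its inverse. So reversing all circles acts nontrivially on some space of Jacobi diagrams on circles. Every diagram is a disjoint union of connected ones, so it acts nontrivially on some $\mathcal A^c_{g-1}(m)$. Apply Corollary \ref{C:links} with distinct labels.
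\end{proof}

The next corollary concerns trivalent graphs decorated by homomorphisms $\pi_1\Gamma\to\BZ/N$. For large $N$ there are $g!\,e^{O(g)}N^g$ of these before any relations are imposed.

\begin{cor}
Let $L$ be $\BQ$ or $\det\Ho_1$. There is a constant $c_g$ such that, for all $N\ge1$,
\[
\dim\PP\big(\BQ[\Ho^1(-;\BZ/N)]\otimes L\big)\le12^{3g-3}N^g+c_gN^{g-1}.
\]
\end{cor}

\begin{proof}
After extending scalars, the finite Fourier transform identifies $\BQ[\Ho^1(-;\BZ/N)]$ with $\BQ[\Ho_1(-;\BZ/N)]$, which is a quotient of $\BQ[\Fl]$. Since $\PP$ is right exact, the space is spanned by the reductions modulo $N$ of Wilson flows. Those supported on fewer than $g$ cycles number at most $c_gN^{g-1}$. A graph with first Betti number $g$ and $g$ disjoint cycles is planar, and it carries $N^g$ flows modulo $N$. There are at most $12^{3g-3}$ connected planar graphs with $3g-3$ edges \cite{Tutte}.
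\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

Let $\g$ be a metric Lie algebra. To evaluate a Jacobi diagram $\Gamma$ with $k$ legs, one places the cubic form $\langle[x,y],z\rangle$ at each vertex and contracts along the edges with the inverse of the metric. The result is a $\g$-invariant morphism $w(\Gamma)\colon\g^{\otimes k}\to\unit$. For unlabelled legs we restrict it to the symmetric tensors, and regard it as a polynomial of degree $k$ on $\g$. We write morphisms in element notation.

The first step is the following statement, which will be applied to the grading by $\ad h$.

\begin{prop}\label{P:cartan}
Let $\g=\bigoplus\g_n$ be a metric Lie algebra with a finite $\BZ$-grading, for which the bracket and the form have degree zero. Suppose that $\g_0$ is abelian. If $\Gamma$ is connected and $k$ is odd, then $w(\Gamma)$ vanishes on $\g_0^{\otimes k}$.
\end{prop}

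\begin{proof}
Take $n=k$ and $s=0$ in Section \ref{S:graphs}. The inverse of the metric is a sum of components $\unit\to\g_j\otimes\g_{-j}$. For a flow $p$, define $w(\Gamma,p)\colon\g_0^{\otimes k}\to\unit$ by using on each edge the component prescribed by $p$. The cubic form vanishes unless its three degrees add up to zero. So on $\g_0^{\otimes k}$ we have the finite sum
\begin{equation}\label{E:sum}
w(\Gamma)=\sum_pw(\Gamma,p).
\end{equation}
The Jacobi identity, restricted to four homogeneous components, is the IHX relation for graphs with flows. Hence $w(\Gamma,p)$ defines a linear map on $\PP(\BQ[\Fl]\otimes\det\Ho_1)$, and so does $w(\Gamma,-p)$. We claim that
\begin{equation}\label{E:sym}
w(\Gamma,-p)=(-1)^kw(\Gamma,p).
\end{equation}
By Theorem \ref{T:flow}, it is enough to prove this when $p$ is a Wilson flow.

If some vertex is not on the support of $p$, it contributes the cubic form of $\g_0$, and both sides vanish. Otherwise all $2g-2+k$ vertices lie on the cycles of $p$. Consider a cycle with label $j$ and $r$ vertices. Up to a sign that depends only on the orientations of these vertices, it contributes
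\[
\tr_{\g_j}(\ad x_1\cdots\ad x_r),\qquad x_1,\dots,x_r\in\g_0.
\]
For the flow $-p$, the trace is taken over $\g_{-j}$ instead. This is the dual of the $\g_0$-module $\g_j$, and the operators $\ad x_l$ commute. Therefore
\begin{align*}
\tr_{\g_{-j}}(\ad x_1\cdots\ad x_r)&=(-1)^r\tr_{\g_j}(\ad x_r\cdots\ad x_1)\\
&=(-1)^r\tr_{\g_j}(\ad x_1\cdots\ad x_r).
\end{align*}
The product of these signs over all cycles is $(-1)^{2g-2+k}$, which proves \eqref{E:sym}. Summing over $p$ and using \eqref{E:sum}, we get $w(\Gamma)=-w(\Gamma)$ on $\g_0^{\otimes k}$.
\end{proof}

To pass from $\g_0$ to $\g$, we use a formal version of the density of the conjugates of a Cartan subalgebra.

\begin{lemma}\label{L:slice}
Let $\dd=\p\oplus\m$ be a Lie algebra, where $\p$ is a subalgebra and $\m$ is any complement. Suppose that there is $h\colon\unit\to\p$ such that $\ad h$ is invertible on $\dd/\p$. Then an invariant symmetric form $f\colon\dd^{\otimes k}\to\unit$ that vanishes on $\p^{\otimes k}$ is zero.
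\end{lemma}

\begin{proof}
Let $j\ge1$, and suppose that $f$ vanishes whenever fewer than $j$ of its arguments lie in $\m$ and the rest lie in $\p$. For $x\in\p$ and $y_l\in\m$, put
\[
F(x;y_1,\dots,y_j)=f(x,\dots,x,y_1,\dots,y_j).
\]
Apply the invariance of $f$ under $y_1$ to the arguments $(x,\dots,x,y_2,\dots,y_j)$, with $k-j+1$ copies of $x$. The terms in which $y_1$ acts on some $y_l$ vanish by assumption. What remains is
\[
F(x;A_xy_1,y_2,\dots,y_j)=0,
\]
where $A_x$ is the operator induced by $\ad x$ on $\m\cong\dd/\p$.

Replace $x$ by $h+x$. Since $A_h$ is invertible, induction on the degree in $x$ shows that all homogeneous components of $F(h+x;\dots)$ vanish. The top component is $F(x;\dots)$. So $F=0$, and the lemma follows by induction on $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}(1)]
A diagram with an odd number of legs has a connected component with an odd number of legs, so we may assume that it is connected. Since $\ad h$ is a derivation preserving the form, the bracket and the form have degree zero. Since $[h,h]=0$, the element $h$ lies in $\g_0$. By Proposition \ref{P:cartan}, the invariant polynomial $w(\Gamma)$ vanishes on $\g_0$. By Lemma \ref{L:slice} with $\p=\g_0$, it vanishes on $\g$.

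For the last assertion of the theorem, recall from \cite{BN} that symmetrization identifies Jacobi diagrams with unlabelled legs and chord diagrams on a circle. Under this identification, reversing the circle acts by $(-1)^k$. So the Kontsevich integrals of a knot and its inverse differ by diagrams with an odd number of legs.
\end{proof}

Now let $\g$ be as in part (2). By a point of a Lie superalgebra we mean an even element with coefficients in a Grassmann algebra.

Let $\Gamma$ be connected, with an odd number $k$ of unlabelled legs. Since $\PP_{g,k}=0$ for $g\le2$ (see \cite{Ku2}), we assume $g\ge3$. By the AS relation, we may also assume that no two legs meet at a vertex. Then $\Gamma$ is a trivalent graph, its \emph{skeleton}, with legs attached along its edges. To evaluate it at a point $X$, one inserts the operator $\ad X$ at each leg.

The same rule makes sense when $X$ is a point of the Lie superalgebra $\dd(\g)$ of all derivations of $\g$ that preserve the form. It defines a $\dd(\g)$-invariant polynomial $f_\g$ on $\dd(\g)$. We will prove that $f_\g=0$. The reduction to simple algebras is in the spirit of Vogel \cite{Vo}.

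\begin{lemma}\label{L:ideal}
Let $I\subset\g$ be an isotropic ideal. If $X$ preserves $I$, then $f_\g(X)=f_{I^\perp/I}(X)$.
\end{lemma}

\begin{proof}
Choose a decomposition of $\g$ into subspaces of weights $1,0,-1$, where $I$ has weight $1$, the weights $1$ and $0$ together span $I^\perp$, and the form pairs opposite weights. Invariance of the form gives $[I,I^\perp]=0$. So the cubic form vanishes on triples of positive total weight, and on triples of total weight zero other than $(0,0,0)$. The bilinear form $\langle Xa,b\rangle$ also vanishes in positive total weight.

Expand $f_\g(X)$ according to the weights on all half-edges. In each term the weights add up to zero. So in a nonzero term they add up to zero at each vertex of the skeleton and at each insertion of $X$. It follows that all the weights are zero, and these terms make up $f_{I^\perp/I}(X)$.
\end{proof}

\begin{lemma}\label{L:simple}
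If $\s$ is a simple metric Lie superalgebra, then $f_\s=0$.
\end{lemma}

\begin{proof}
The simple Lie superalgebras with an even nondegenerate invariant form are the basic classical ones, including the simple Lie algebras and $\mathfrak{psl}(r|r)$, and the Hamiltonian algebras $H(2r)$ with $r\ge3$ \cite{Kac,BKLS}. Their derivations are determined in \cite[\S5.1]{Kac}. The algebra $\dd=\dd(\s)$ equals $\s$, with the following exceptions:
\begin{itemize}
\item $\dd=\mathfrak{pgl}(r|r)$ for $\s=\mathfrak{psl}(r|r)$ with $r\ge3$;
\item $\dd=\mathfrak{sl}_2\ltimes\s$ for $\s=\mathfrak{psl}(2|2)$;
\item $\dd=\widetilde H(2r)$, the Poisson superalgebra on $\xi_1,\eta_1,\dots,\xi_r,\eta_r$ modulo constants, for $\s=H(2r)$.
\end{itemize}
Let $h$ be a generic integral element of a maximal torus of $\dd$. Its centralizer $\dd_0$ is abelian. In the last case it is spanned by the products of the elements $\xi_l\eta_l$, and in the other cases it is the torus itself.

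Form the double extension $\mathfrak e=\dd\oplus\s\oplus\dd^*$ \cite{BB}. This is a metric Lie superalgebra in which $\dd$ acts naturally on the three summands. The subspace $\dd^*$ is an abelian ideal commuting with $\s$. The bracket of $a,b\in\s$ is their bracket in $\s$ plus the functional $D\mapsto\pm\langle Da,b\rangle$.

Since $\s\subset\dd$, the element $h$ acts diagonally on $\mathfrak e$ with integer eigenvalues, and $\s_0\subset\dd_0$. Hence its centralizer $\dd_0\oplus\s_0\oplus\dd_0^*$ is abelian. By part (1) of the theorem, $\Gamma$ vanishes on $\mathfrak e$. Lemma \ref{L:ideal}, applied to the ideal $\dd^*$, shows that $f_\s(X)=0$ for every point $X$ of $\dd$.
\end{proof}

We can now finish the proof.

\begin{proof}[Proof of Theorem \ref{T:main}(2)]
We show that $f_\g=0$ by induction on $\dim\g$. Write $\dd=\dd(\g)$. The claim is clear if $\g$ is abelian.

Suppose that $\dd$ preserves an ideal $J\neq0,\g$. If $J\cap J^\perp\neq0$, apply Lemma \ref{L:ideal} to this isotropic ideal and use the induction hypothesis. Otherwise $\g=J\oplus J^\perp$. Since $\Gamma$ is connected, $f_\g(X)=f_J(X)+f_{J^\perp}(X)=0$.

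So we may assume that $\g$ is nonabelian and has no proper nonzero ideal stable under all derivations. By the super version of Block's theorem \cite{Kac,Ch}, we have
\[
\g\cong\s\otimes\Lambda,\qquad\Der\g=(\Der\s\otimes\Lambda)\rtimes\Der\Lambda,
\]
where $\s$ is simple and $\Lambda$ is the Grassmann algebra on generators $\xi_1,\dots,\xi_m$. The case $m=0$ is Lemma \ref{L:simple}, so let $m\ge1$.

Since $\s$ is perfect, invariance shows that $\langle a\otimes u,b\otimes v\rangle$ depends on $u$ and $v$ only through $uv$. The invariant forms on $\s$, of either parity, span a space of dimension at most one. Hence
\[
\langle a\otimes u,b\otimes v\rangle=\pm(a,b)\int\rho\,uv,
\]
where $(\ ,\ )$ is an even or odd invariant form on $\s$, the integral is the Berezin integral, and $\rho\in\Lambda$ is even and invertible.

Let $m=1$. Then $\rho$ is constant. Grade $\g$ by the degree in $\xi_1$. The cubic form and the inverse of the metric are both concentrated in total degree one. The skeleton has $2g-2$ vertices and $3g-3$ edges. So in a nonzero term of $f_\g(X)$, the degrees of the inserted components of $X$ add up to $1-g\le-2$. But the only component of negative degree is $\zeta\,\partial/\partial\xi_1$, of degree $-1$. Its coefficient $\zeta$ is odd, so it occurs at most once. Thus $f_\g=0$.

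Let $m\ge2$. The ideal $I=\s\otimes\Lambda^m$ is isotropic. Let $\p\subset\dd$ be its stabilizer. By Lemma \ref{L:ideal} and induction, $f_\g$ vanishes on $\p$. The quotient $\dd/\p$ embeds in the space of constant vector fields on $\Lambda$. By Lemma \ref{L:slice}, it is enough to find an even vector field $h\in\Der\Lambda$ that preserves the form, has no constant term, and has an invertible linear part.

The field $h$ preserves the form exactly when
\[
\dv_\rho h=\dv h+h(\log\rho)=0.
\]
Start with an invertible traceless linear vector field, which exists because $m\ge2$. Then $\dv_\rho h$ has no constant term. Suppose that its lowest nonzero component has degree $j$. If $j<m$, this component is the divergence of a vector field whose coefficients have degree $j+1$. Subtracting that field from $h$ raises $j$ and does not change the linear part. The case $j=m$ cannot occur, because $\int\rho\,\dv_\rho h=0$. So after finitely many steps we obtain the required $h$.
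\end{proof}

\begin{rmk}
Part (2) concerns Lie superalgebras over a field. It says nothing about metric Lie superalgebras over rings with nilpotent elements, and these need not satisfy the hypothesis of part (1) either.
\end{rmk}

\end{document}
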